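\documentclass{amsart}
\usepackage[letterpaper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sma}{\wedge}
\newcommand{\SC}{\mathrm{SC}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\Half}{\mathrm{Half}}
\newcommand{\Arc}{\mathrm{Arc}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sd}{\mathrm{sd}}
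\newcommand{\id}{\mathrm{id}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cyc}{\mathrm{cyc}}

\title{Cartier Formulae in All Arities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strict form of Rezchikov's cyclotomic Deligne conjecture, with a necessary correction concerning the angle marking. For every associative ring spectrum $A$, the operad of disks on a cylinder acts on models of $THC(A)$ and $THH(A)$, and the $C_m$-geometric fixed points of the operations of arity $nm$ are the operations of arity $n$. The noncommutative Cartier formula is the case of a single configuration, with $n=1$ and $m$ prime. We also show that the $p$-curvature of the Getzler-Gauss-Manin connection is the $p$-fold cap product with the Kodaira-Spencer class, for every prime and every dg algebra over a base with \'etale coordinates. This follows from an integral identity valid for every cyclic group.
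\end{abstract}

\maketitle

\section{Introduction}

This paper strengthens the two main algebraic results of Rezchikov's work \cite{Rez} on noncommutative Cartier formulae. The first says that the cyclotomic structure map of $THH$ carries the cap product to a $p$-fold cap product. It was conjectured there to be one instance of a law governing all operations of $THC$ on $THH$, and we prove this law. The second computes the $p$-curvature of a smooth and proper family of dg categories at large primes. We remove the hypotheses on the family and on the prime.

We begin with the cap products. Let $A$ be an associative ring spectrum. Put $\T=\R/\Z$, let $C_m\subset\T$ be the subgroup of order $m$, and let $\rho_m\colon\T\to\T/C_m$ be division by $m$. For an $A$-bimodule $N$, write $\tr_m(N)$ for the derived tensor product over $A$ of $m$ copies of $N$ arranged in a circle. The group $C_m$ acts on it by rotation, and $\tr_m(A)\simeq THH(A)$. Since $THC(A)$ is the spectrum of bimodule endomorphisms of $A$, it acts on each of the $m$ copies. This gives the $C_m$-equivariant \emph{$m$-fold cap product}
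\[
\cap^m\colon THC(A)^{\sma m}\sma THH(A)\to THH(A).
\]
Write $\phi_m$ for the cyclotomic structure maps and $\Delta$ for the Hill-Hopkins-Ravenel diagonal. The noncommutative Cartier formula \cite[Theorem 1.5]{Rez} is the relation
\begin{equation}\label{eq:cartier}
\phi_p\circ\cap^1\simeq\Phi^{C_p}(\cap^p)\circ(\Delta\sma\phi_p).
\end{equation}

The conjecture \cite[Appendix A]{Rez} concerns the following two-colored operad. Let $\cO^\cup=\EE_2$ be the little disks operad. A point of $\Cyl(n)$ is a height $L>0$ together with $n$ labelled, disjoint, closed round disks embedded in $\T\times(0,L)$. For $n=0$ we also allow $L=0$. Write $x\star x'$ for $x$ stacked on top of $x'$. Set $\cO^\cap(n)=\T\times\Cyl(n)$, and call the first coordinate the \emph{angle marking}. Little disks can be inserted into a point of $\cO^\cap(n)$, and two such points compose by
\[
(s,x)\circ(s',x')=(s+s',\,x\star sx').
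\]
The circle acts on $\cO^\cap(n)$ by rotating the disks and fixing the angle marking.

Label $nm$ disks by $C_m\times\{1,\dots,n\}$, and let $C_m$ act on $\cO^\cap(nm)$ by rotating the disks and translating the labels. Thus $(s,\tilde x)$ is fixed when the disk $(g,i)$ is the translate by $g$ of the disk $(0,i)$ for all $g,i$. Multiplication by $m$ on $\T\times\R$ then maps $\tilde x$ onto a configuration $x$ of $n$ disks. We obtain a covering map of degree $m^{n+1}$,
\[
q_m\colon\cO^\cap(nm)^{C_m}\to\cO^\cap(n),\qquad q_m(s,\tilde x)=(ms,x).
\]

\begin{theorem}\label{thm:main}
Let $A$ be an associative ring spectrum. There are a cofibrant orthogonal spectrum $Z$, an orthogonal $\T$-spectrum $T$ with isomorphisms $\phi_m\colon T\to\rho_m^*\Phi^{C_m}T$, and a strict action $\mu$ of $(\cO^\cup,\cO^\cap)$ on $(Z,T)$, with the following properties.
\begin{enumerate}
\item We have $Z\simeq THC(A)$, and $T\simeq THH(A)$ as genuine cyclotomic spectra. The angle marking acts through the circle action. Each point $(0,\tilde x)\in\cO^\cap(m)^{C_m}$ acts by $\cap^m$, as a map of spectra with homotopy $C_m$-action.
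\item For all $n\ge0$ and $m\ge1$, the square of orthogonal spectra
\begin{equation}\label{eq:main}
\begin{tikzcd}[column sep=huge]
\cO^\cap(nm)^{C_m}_+\sma Z^{\sma n}\sma T\ar[r,"\mu\circ(q_m\sma\id)"]\ar[d,"\id\sma\Delta\sma\phi_m"']&T\ar[d,"\phi_m"]\\
\Phi^{C_m}\big(\cO^\cap(nm)_+\sma Z^{\sma nm}\sma T\big)\ar[r,"\Phi^{C_m}\mu"']&\Phi^{C_m}T
\end{tikzcd}
\end{equation}
commutes strictly. Its vertical maps are isomorphisms, and its geometric fixed points agree with the derived ones. It is $\T$-equivariant, where $\T$ acts on the two copies of $T$ in the top row through multiplication by $m$.
\item The factorization homology $U$ of $Z$ over the cylinder has a model which is a strict monoid in genuine cyclotomic spectra. The spectrum $T$ is a strict cyclotomic $U$-module, and $\mu$ is induced by this module structure.
\end{enumerate}
\end{theorem}

Taking $n=1$, $m=p$ and a single configuration gives \eqref{eq:cartier}. Our genuine model of $\cap^p$ is compared with that of \cite{Rez} at the level of homotopy $C_p$-actions, which is all that the Tate form of \eqref{eq:cartier} involves. The proof of parts (2) and (3) applies to every algebra over the Swiss cheese operad.

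\begin{remark}\label{rk:correction}
In \cite{Rez} the conjecture is written with a map $\cO^\cap(n)\to\cO^\cap(nm)^{C_m}$ which takes the $m$-fold cover. This must be read as the multivalued inverse of $q_m$. By \eqref{eq:main}, the resulting composite does not depend on the branch.

No single-valued map can work for $m\ge2$, even up to homotopy and for $n=0$. Indeed, $\cO^\cap(0)\simeq\T$, and a self-map of degree $e$ making the square commute would give $d=em\cdot d$ for the Connes operator $d$ on $H_*(THH(A);\Z)$. For $A=\mathbb S[t]$ this homology is $HH_*(\Z[t])$, which is torsion-free with $d\neq0$. Hence $em=1$, which is impossible.
\end{remark}

\begin{remark}
The action of the operad on $(THC,THH)$, without cyclotomic structure, is due to Horel \cite{Hor}; see also Iwanari \cite{Iw}. We follow Horel in obtaining it from Thomas's Swiss cheese theorem \cite{Th} and factorization homology with boundary. The relation between the cyclotomic structure and coverings of the circle is well known; see \cite{ABG,AMR,Hv}. It is also formal that $THH(A)$ is a module over $THH(THC(A))$ in the $\infty$-category of cyclotomic spectra, because $THH$ is symmetric monoidal \cite{NS} and $THC(A)$ is the center of $A$ \cite[\S5.3.1]{HA}. What Theorem \ref{thm:main} adds is a strict genuine model, together with a description of the structure maps on the configuration spaces.
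\end{remark}

We now turn to connections. Let $k$ be a commutative ring and $R$ a commutative $k$-algebra. We call $x_1,\dots,x_n\in R$ \emph{coordinates} if $k[x_1,\dots,x_n]\to R$ is flat and has zero cotangent complex. We write $\partial_i$ for the dual derivations. Smooth algebras have coordinates locally. The rings $\F_p[[x]]$ and $\F_p((x))$ have the coordinate $x$ over $\F_p$, because their relative Frobenius over $\F_p[x]$ is an isomorphism.

Let $A$ be a dg algebra over $R$, and let $\nabla$ be the Getzler-Gauss-Manin connection on $HP_*(A/R)$ \cite{Get,PVV}. Let $u$ be the generator of $H^2(B\T)$. For a $k$-derivation $D$ of $R$, the operator $u\nabla_D$ is induced by a $\T$-equivariant map $HH(A/R)\to HH(A/R)[2]$, which we also call $u\nabla_D$ (Section \ref{sec:connection}). The underlying map is the cap product with the Kodaira-Spencer class $\kappa_D\in HH^2(A/R)$. We fix the sign of $\kappa_D$ by this property.

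\begin{theorem}\label{thm:pcurv}
Let $R$ be a $k$-algebra with coordinates, and let $A$ be any $\Z$-graded or $\Z/2$-graded dg algebra over $R$.
\begin{enumerate}
\item For every $m\ge1$ and every $i$,
\[
(u\nabla_{\partial_i})^m=\cap^m(\kappa_{\partial_i}^{\otimes m},-)
\]
as maps $HH(A/R)\to HH(A/R)[2m]$ in the derived category of $k$-modules with $C_m$-action.
\item If $k$ is an $\F_p$-algebra, then for every $k$-derivation $D$ of $R$,
\[
\nabla_D^p-\nabla_{D^p}=u^{-p}\,\cap^p(\kappa_D^{\otimes p},-)
\]
on $\pi_*HH(A/R)^{tC_p}=HP_*(A/R)\oplus\theta\, HP_*(A/R)$. Here $\theta$ generates $H^1(BC_p;\F_p)$.
\end{enumerate}
\end{theorem}

The proof applies equally to small dg categories, with sums over objects inserted in the bar constructions. Since $\tr_p$ is a functor, the theorem implies that the $r$-th power of the $p$-curvature along $D$ vanishes whenever $\kappa_D^r=0$.

Up to conventions, part (2) is proved in \cite[Theorem 1.23]{Rez} for smooth and proper $\Z$-graded categories defined over $\Z[1/N][[x]]$ or $\Z[1/N]((x))$. There $p$ must exceed a bound depending on the category, and Hochschild homology must have no $p$-torsion. An earlier form, under similar boundedness assumptions, is due to Petrov, Vaintrob and Vologodsky \cite{PVV}. Chen asked whether the formula holds in general \cite[\S1.4]{Ch1}. He then proved a version for the connection in the $u$-direction, over a field of odd characteristic and up to a constant \cite[Corollary 1.6]{Ch2}. Seidel \cite{Sei} has proved an analog for an abstract class of closed string field theories. Theorem \ref{thm:pcurv} answers Chen's question over every base with coordinates.

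The proof of Theorem \ref{thm:pcurv} needs no lift to the sphere, and is independent of Theorem \ref{thm:main}. We show that both sides come from endomorphisms of $R$ as a module over $HH(R/k)$, and compare these for $R=\Z[x]$ using the grading. Describing the connection through $HH(R/k)$ is an idea found in \cite{Rez,Ant}. The view of $p$-th powers of vector fields as Steenrod powers is in the spirit of Lonergan's work \cite{Lon}.

\vspace{5pt}
\paragraph{\bf Summary of paper.} Section \ref{sec:background} collects the results that we quote. Section \ref{sec:coverings} constructs cyclotomic spectra from configuration spaces. Section \ref{sec:action} proves parts (2) and (3) of Theorem \ref{thm:main}, and Section \ref{sec:comparison} proves part (1). Section \ref{sec:connection} expresses the connection and the cap products in terms of $HH(R/k)$, and Section \ref{sec:pcurv} proves Theorem \ref{thm:pcurv}.

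\section{Background and Conventions}\label{sec:background}

\subsection{Geometric fixed points}

An orthogonal spectrum is a based continuous functor on the category $\mathcal J$ of finite-dimensional inner product spaces. Here $\mathcal J(V,W)$ is the Thom space of the orthogonal complement bundle over the space of isometric embeddings. We write $F_V=\mathcal J(V,-)$. The word \emph{cofibrant} refers to the standard stable model structure.

A $G$-spectrum is an orthogonal spectrum $Y$ with a $G$-action. For a representation $W$ we give $Y(W)$ the diagonal action. We use the monoidal geometric fixed points of \cite[\S V.4]{MM},
\[
\Phi^{C_m}Y=\int^W F_{W^{C_m}}\sma Y(W)^{C_m}.
\]
The coend runs over $C_m$-representations, with morphism spaces $\mathcal J(W,W')^{C_m}$. Thus a point $y\in Y(W)^{C_m}$ has a class $[y]\in(\Phi^{C_m}Y)(W^{C_m})$, and $[f_*y]=(f^{C_m})_*[y]$.

We give $W^{C_m}$ the induced inner product divided by $m$, so that the diagonal $V\to(V^{\oplus m})^{C_m}$ is an isometry. This convention changes $\Phi^{C_m}$ by a rescaling automorphism of $\mathcal J$. That automorphism is joined to the identity by a path of rescalings, so it has no homotopical effect.

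If $Y$ is a $\T$-spectrum, then $\T/C_m$ acts on $\Phi^{C_m}Y$ by functoriality, and we put $\Phi_m=\rho_m^*\Phi^{C_m}$. There is a monoidal structure map $[y]\sma[y']\mapsto[y\sma y']$. There is also an iteration map $\Phi_{lm}Y\to\Phi_l\Phi_mY$, given by $[y]\mapsto[[y]]$.

For $G$ finite cyclic, call a $G$-spectrum \emph{cellular} if it is a retract of one built from cells
\[
G_+\sma_KF_V\sma(S^{r-1}_+\to D^r_+),
\]
with $K\subset G$ and $V$ a $K$-representation. A $\T$-spectrum is cellular if it is so over each finite subgroup. The following facts are standard; see \cite[\S V.4]{MM}, \cite[Appendix B]{HHR}, \cite[\S2]{ABG} and \cite{BDS}.

\begin{proposition}\label{prop:standard}
Let $G$ be a finite cyclic group containing $C_m$.
\begin{enumerate}
\item The functor $\Phi^{C_m}$ preserves wedges, and preserves pushouts and sequential colimits along relative cell complexes. It annihilates spectra induced from subgroups not containing $C_m$.
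\item On cellular spectra, $\Phi^{C_m}$ preserves cellularity and computes the derived geometric fixed points. The monoidal and iteration maps are isomorphisms there, and $\Phi^{C_m}(K\sma Y)\cong K^{C_m}\sma\Phi^{C_m}Y$ for a based $G$-CW complex $K$.
\item Let $S$ be a finite $G$-set, and let $X_j$, $j\in S$, be cofibrant spectra depending only on the orbit of $j$. Then $\bigwedge_SX_j$ is cellular. If $C_m$ acts freely on $S$, the diagonal
\[
\Delta\colon\bigwedge_{S/C_m}X_j\to\Phi^{C_m}\bigwedge_SX_j,
\]
which repeats each entry along its orbit, is an isomorphism.
\end{enumerate}
\end{proposition}

\begin{definition}
A \emph{Frobenius structure} on a $\T$-spectrum $Y$ is a family of $\T$-maps $\phi_m\colon Y\to\Phi_mY$ such that $\phi_1=\id$ and $\Phi_l(\phi_m)\phi_l$ equals $\phi_{lm}$ followed by the iteration map. We call $Y$ \emph{strictly cyclotomic} if moreover $Y$ is cellular and all $\phi_m$ are isomorphisms.
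\end{definition}

The inverses of the $\phi_m$ make a strictly cyclotomic spectrum a genuine cyclotomic spectrum in the sense of \cite{BM}. Let $f$ be a map of strictly cyclotomic spectra which is an underlying equivalence. Then every $\Phi_mf\cong f$ is an equivalence, so $f$ is an equivalence of genuine cyclotomic spectra.

For a cofibrant associative ring spectrum $A$, the cyclic bar construction $|N^\cyc A|$ is strictly cyclotomic. Its structure maps come from $\Delta$ and edgewise subdivision \cite[\S4]{ABG}. As in \cite{Rez}, this is our definition of the cyclotomic spectrum $THH(A)$.

\subsection{Bar constructions}

Let $P$ be a colored topological operad and $M$ a right $P$-module, indexed on finite colored sets $I$. For a family $X$ of spectra indexed by the colors, put
\[
M\circ X=\bigvee_{[I]}M(I)_+\sma_{\Aut(I)}X^{\sma I}.
\]
If $X$ is a $P$-algebra, $M\circ_PX$ is the coequalizer of $M\circ P\circ X\rightrightarrows M\circ X$. The bar construction is
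\[
B(M,P,X)=\big|[q]\mapsto M\circ P^{\circ q}\circ X\big|=M\circ_PB(P,P,X).
\]
In every bar construction below, the groups $\Aut(I)$ act freely and the spectra underlying $X$ are cofibrant. The orbits above are then homotopy orbits. Hence $B(M,P,X)$ preserves equivalences in $X$, and preserves aritywise equivalences and homotopy colimits in $M$.

\subsection{The Swiss cheese operad}

The operad $\SC$ has two colors, $\mathsf f$ (disks) and $\mathsf h$ (half-disks). The operations with output $\mathsf f$ form $\EE_2$. The operations with output $\mathsf h$ form spaces $\SC(n,l)$, for $n,l\ge0$, of configurations of $n$ disks and $l$ half-disks in the upper unit half-disk. The pieces are disjoint, the half-disks are centered on the real axis, and the disks do not meet that axis. We identify $\SC(0,-)$ with $\EE_1$.

For an $\EE_1$-algebra $A$, the derived composite $A^{sc}=\SC(1,-)\circ_{\EE_1}A$ is an $A$-bimodule. Forgetting the disk gives an equivalence $A^{sc}\to A$. An $\SC$-algebra $(Z,A)$ determines a bimodule map $\alpha\colon Z\sma A^{sc}\to A$.

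\begin{theorem}[Thomas {\cite[Theorem 2.2.1 and \S3]{Th}}; see also \cite{Hor}]\label{thm:thomas}
Every associative ring spectrum is equivalent, as an $\EE_1$-algebra, to the component $A$ of an $\SC$-algebra $(Z,A)$ for which the adjoint of $\alpha$ is an equivalence
\[
Z\to F_{A\sma A^\op}(A^{sc},A)\simeq THC(A)
\]
onto the derived mapping spectrum.
\end{theorem}

Thomas works with an operad equivalent to $\SC$. By rectification \cite{PS} and cofibrant replacement, we may take $(Z,A)$ to be a strict $\SC$-algebra in orthogonal spectra with $Z$ and $A$ cofibrant as spectra.

\section{Coverings and the diagonal}\label{sec:coverings}

In this section we show that pulling back configurations along coverings of the circle produces cyclotomic spectra. Throughout, $P$ is $\SC$ or $\EE_1$.

\subsection{Modules with pullbacks}

Let $M$ be a right $P$-module in $\T$-spaces such that each $\Aut(I)$ acts freely on $M(I)$. Let $\bar M=\coprod_{[I]}M(I)/\Aut(I)$ be the space of unlabelled configurations. Each $x\in\bar M$ has a finite colored set $I_x$ of \emph{pieces}, and these sets form a covering space of $\bar M$.

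\begin{definition}\label{def:pullbacks}
A system of \emph{pullbacks} on $M$ consists of homeomorphisms $\bar M\to\bar M^{C_m}$, $x\mapsto x^{(m)}$, and color-preserving maps $\pi\colon I_{x^{(m)}}\to I_x$ continuous in $x$. We require that $C_m$ act freely on $I_{x^{(m)}}$ with quotient map $\pi$. We also require the identities
\[
x^{(1)}=x,\quad (x^{(m)})^{(l)}=x^{(lm)},\quad (sx)^{(m)}=\tfrac sm\,x^{(m)},\quad \big(x\circ(p_i)_i\big)^{(m)}=x^{(m)}\circ(p_{\pi j})_j,
\]
compatibly with the maps $\pi$, for $s\in\T$ and operations $p_i$ of $P$.
\end{definition}

We use five examples. The first is $\Cyl$, a right $\SC$-module with no inputs of color $\mathsf h$. The second is $\Half$. Its points consist of a height $L>0$ and disjoint disks and half-disks embedded in $\T\times[0,L)$, where the half-disks are centered on $\T\times0$ and the disks avoid it. The third is the right $\EE_1$-module $\Half_0\subset\Half$ of configurations with no disks.

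In these three cases $x^{(m)}$ is the preimage of $x$ under multiplication by $m$ on $\T\times\R$, and has height $L/m$. The identities are immediate. A nontrivial rotation moves every center, so $C_m$ permutes the pieces of an invariant configuration freely. Each piece is then disjoint from its translates, and therefore embeds in the quotient cylinder. This gives the continuous inverse to $x\mapsto x^{(m)}$.

The fourth example is the right $\EE_1$-module $\Arc$ of possibly degenerate arcs. We set $\Arc(\emptyset)=*$. For $|I|=l>0$, a point of $\Arc(I)$ is a sequence of real numbers
\[
\cdots\le a_j\le b_j\le a_{j+1}\le\cdots,\qquad (a_{j+l},b_{j+l})=(a_j+1,b_j+1),
\]
together with a bijection $\Z/l\cong I$, taken modulo shifts of the index $j$. So $\Arc(I)$ is one copy of $\T\times\Delta^{2l-1}$ for each cyclic order on $I$. Little intervals are inserted affinely into $[a_j,b_j]$ and are indexed from left to right. The pullback divides the sequence by $m$.

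To see that this is a homeomorphism onto the fixed points, suppose that translation by $1/m$ shifts the index by $r$. Then shifting by $mr-l$ fixes the sequence. The sequence is nondecreasing and unbounded, so $mr=l$. Hence the sequence is the pullback of a unique one with $r$ pieces, and the inverse map is multiplication by $m$.

The fifth example is the submodule $\Lambda\subset\Arc$ on which $a_j=b_j$ for all $j$.

All these spaces, and those of $P$, are locally compact and semialgebraic for the piecewise linear structure on $\T$. The same holds for each summand of $M\circ P^{\circ q}$. They therefore admit triangulations which are equivariant for a given finite group and compatible with finitely many given closed invariant semialgebraic subsets.

\subsection{The Frobenius structure}

Let $x\in\bar M$. For $i\in I_x$ let $a_i$ be a point of $X(V_i)$, in the component of $X$ having the color of $i$. We write
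\[
\langle x;(a_i)\rangle\in(M\circ X)\Big(\bigoplus_iV_i\Big)
\]
for the resulting point, and use the same notation in $M\circ_PX$. By the universal property of the smash product, a map out of $M\circ X$ is a continuous based assignment on these generators which is natural in each $V_i\in\mathcal J$.

\begin{lemma}\label{lem:frob}
Let $M$ have pullbacks and let $X$ be any $P$-algebra. The formula
\begin{equation}\label{eq:frob}
\phi_m\langle x;(a_i)_{i\in I_x}\rangle=\big[\langle x^{(m)};(a_{\pi j})_{j\in I_{x^{(m)}}}\rangle\big]
\end{equation}
defines a Frobenius structure on $M\circ_PX$. It is natural in $X$ and in maps of modules and operads that preserve pullbacks.
\end{lemma}

\begin{proof}
Put $W=\bigoplus_jV_{\pi j}$, with $C_m$ permuting the summands. The point in brackets lies in $(M\circ_PX)(W)$. Rotation by $g\in C_m$ moves the piece $j$ to the piece $gj$, which has the same label, and $g$ moves the summand $j$ of $W$ to the summand $gj$. So the point is fixed. The diagonal is an isometry $\bigoplus_iV_i\cong W^{C_m}$, so its class lies at the correct level.

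Locally in $x$ we may identify $I_{x^{(m)}}$ with $C_m\times I_x$, which shows that the formula is continuous. Two such identifications differ by an equivariant isometry of $W$ which is the identity on $W^{C_m}$. They therefore give the same class. A morphism $f\in\mathcal J(V_i,V_i')$, applied in all summands over $i$, is a $C_m$-fixed morphism whose fixed part is $f$. Hence the formula is natural in $V_i$. It is clearly based, so it defines a map $M\circ X\to\Phi_m(M\circ_PX)$.

The coequalizer identifies $\langle x\circ(p_i);(a)\rangle$ with $\langle x;(p_i(a))\rangle$. By the last identity of Definition \ref{def:pullbacks}, the pullbacks of these two points are
\[
\langle x^{(m)}\circ(p_{\pi j});(a)\rangle\quad\text{and}\quad\langle x^{(m)};(p_{\pi j}(a))\rangle,
\]
with the labels $a$ repeated. These are the same point of $(M\circ_PX)(W)$, for the same representation $W$. So the map descends to $M\circ_PX$. The other three identities give $\phi_1=\id$, compatibility with iteration, and $\T$-equivariance. Naturality is visible in \eqref{eq:frob}.
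\end{proof}

\begin{proposition}\label{prop:strict}
Let $M$ be one of the five examples, and let $X$ be a $P$-algebra whose underlying spectra are cofibrant. Then $B(M,P,X)$ is strictly cyclotomic.
\end{proposition}

\begin{proof}
Let $N_q$ be the space of unlabelled configurations of $M\circ P^{\circ q}$. A point of $N_q$ is a configuration $x\in\bar M$ with a $q$-level tree of operations attached to each piece. Its own pieces are the leaves of these trees. Let $N_q'\subset N_q$ be the closed subspace on which some level consists entirely of identities.

Such a point is $C_m$-fixed exactly when $x$ is fixed and the trees are constant on orbits of pieces. So pulling back $x$ and repeating the trees is a homeomorphism of pairs
\begin{equation}\label{eq:pair}
(N_q,N_q')\cong(N_q,N_q')^{C_m}.
\end{equation}
The group $C_m$ acts freely on the leaves of a fixed point, and the quotient is the set of leaves of the corresponding point on the left.

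The $q$-skeleton of $B(M,P,X)$ is obtained from the $(q-1)$-skeleton by attaching the family of spectra $X^{\sma I_y}$, $y\in N_q$, over the pair
\[
(N_q\times\Delta^q,\ N_q'\times\Delta^q\cup N_q\times\partial\Delta^q).
\]
Fix a finite subgroup $G\subset\T$ and a $G$-CW structure on this pair. Over a cell $G/K\times D^r$, the covering by pieces is induced from $D^r\times S$ for a colored $K$-set $S$. That cell therefore attaches
\[
G_+\sma_KX^{\sma S}\sma(S^{r-1}_+\to D^r_+).
\]
By Proposition \ref{prop:standard}(3), $B(M,P,X)$ is cellular.

Now take $G=C_m$. By Proposition \ref{prop:standard}(1), $\Phi^{C_m}B(M,P,X)$ is built from the cells with $K=C_m$, each of which attaches $\Phi^{C_m}(X^{\sma S})\sma D^r_+$. Use \eqref{eq:pair} to transport these cells to a CW structure on the original pair. This builds $B(M,P,X)$ from the corresponding pieces $X^{\sma S/C_m}\sma D^r_+$. By \eqref{eq:frob}, $\phi_m$ respects the two filtrations and is $\Delta\sma\id$ on each piece. This is an isomorphism by Proposition \ref{prop:standard}(3). Induction over cells and skeleta shows that $\phi_m$ is an isomorphism.
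\end{proof}

\section{The operad action and the cyclotomic structure}\label{sec:action}

We now construct the objects in Theorem \ref{thm:main} and prove parts (2) and (3). Let $X$ be any $\SC$-algebra with cofibrant underlying spectra. For the theorem, we take the one given by Theorem \ref{thm:thomas}. Define
\[
(Z,A)=B(\SC,\SC,X),\qquad U=\Cyl\circ_\SC(Z,A),\qquad T=\Half\circ_\SC(Z,A).
\]
The $\SC$-algebra $(Z,A)$ is equivalent to $X$. Its underlying spectra are cofibrant, by the cell argument of Proposition \ref{prop:strict} with trivial group. We have $U=B(\Cyl,\SC,X)$ and $T=B(\Half,\SC,X)$, so both are strictly cyclotomic. The spectrum $U$ is the bar construction model for the factorization homology of $Z$ over the cylinder.

\begin{proof}[Proof of Theorem \ref{thm:main}(3)]
A cylinder can be stacked on top of a point of $\Cyl$ or of $\Half$. Stacking is associative and $\T$-equivariant, and it commutes with insertion of operations. Its unit is the empty cylinder of height zero. Hence
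\[
\langle x;(z)\rangle\cdot\langle x';(a)\rangle=\langle x\star x';(z),(a)\rangle
\]
makes $U$ a monoid in $\T$-spectra and $T$ a $U$-module. We have $(x\star x')^{(m)}=x^{(m)}\star x'^{(m)}$. So \eqref{eq:frob} gives
\begin{equation}\label{eq:mult}
\phi_m(v\cdot t)=\phi_m(v)\cdot\phi_m(t)
\end{equation}
for $v$ in $U$ and $t$ in $U$ or $T$, where the product on the right uses the monoidal structure of $\Phi_m$. The unit is also preserved. Thus all the structure maps are maps of strictly cyclotomic spectra.

Let $\cO^\cup=\EE_2$ act on $Z$ by its given structure, and define
\[
\mu\colon\cO^\cap(n)_+\sma Z^{\sma n}\sma T\to T,\qquad \mu\big((s,x);z_1,\dots,z_n;t\big)=\langle x;(z_i)\rangle\cdot st.
\]
This is invariant under $\Sigma_n$. It is compatible with insertion of little disks, by the coequalizer defining $U$. Finally,
\[
\langle x;(z)\rangle\cdot s\big(\langle x';(z')\rangle\cdot s't\big)=\langle x\star sx';(z),(z')\rangle\cdot(s+s')t,
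\]
which is the composition law of $\cO^\cap$. So $\mu$ is a strict action of the colored operad.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Let $(s,\tilde x)\in\cO^\cap(nm)^{C_m}$, and write $q_m(s,\tilde x)=(ms,x)$. Then $\tilde x$ is a labelling of $x^{(m)}$. Let $z=(z_i)$ be labels for $x$, and let $\tilde z$ be the same labels repeated $m$ times. Let $t$ be a generator of $T$, and write $\phi_m(t)=[\tilde t\,]$ as in \eqref{eq:frob}.

Equivariance of $\phi_m$ gives $\phi_m((ms)t)=[s\tilde t\,]$. By \eqref{eq:mult}, the route through the top right corner of \eqref{eq:main} gives
\[
\phi_m\big(\langle x;z\rangle\cdot(ms)t\big)=[\langle\tilde x;\tilde z\rangle]\cdot[s\tilde t\,]=[\langle\tilde x;\tilde z\rangle\cdot s\tilde t\,].
\]
The left vertical map sends our generator to $[(s,\tilde x)\sma\tilde z\sma\tilde t\,]$, and $\Phi^{C_m}\mu$ sends this to the same class. So the square commutes.

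The $C_m$-spectra $Z^{\sma nm}$ and $T$ are cellular, and $\cO^\cap(nm)$ is a $C_m$-CW complex. By Proposition \ref{prop:standard}, the geometric fixed points are derived and the left vertical map is an isomorphism. Lastly, rotating $\tilde x$ by $r$ rotates $x$ by $mr$. Together with the equivariance of $\mu$ and $\phi_m$, this gives the asserted $\T$-equivariance.
\end{proof}

\section{Comparing with $THH$ and the cap products}\label{sec:comparison}

It remains to prove part (1) of Theorem \ref{thm:main}. The equivalence $Z\simeq THC(A)$ is Theorem \ref{thm:thomas}, and the statement about the angle marking holds by the definition of $\mu$. We first identify $T$, and then the operations.

\subsection{Removing the disks}

\begin{lemma}\label{lem:collar}
The inclusion $\Half_0\subset\Half$ induces an equivalence $B(\Half_0,\EE_1,A)\to T$.
\end{lemma}

\begin{proof}
The map factors through $B(\Half,\SC,(Z,A))$, which maps to $T$ by an equivalence because $(Z,A)$ is a realization of free algebras. So we may compare the two bar constructions.

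For $V\subset\T$ open, let $\Half_V\subset\Half$ be the submodule of configurations whose pieces all project into $V$. Let $\Conf_I(V)$ be the space of $I$-tuples of distinct points of $V\times[0,\infty)$, with the points of color $\mathsf h$ on the boundary and the others in the interior. Taking centers gives a map $\Half_V(I)\to\Conf_I(V)$, natural in $V$. Its fibers are defined by linear inequalities in the radii and the height, so they are convex. It has a continuous section, given by small radii and a large height. It is therefore a homotopy equivalence.

Let $\mathcal U$ be the poset of proper open subsets of $\T$ with finitely many components, including the empty set. For a point $y\in\Conf_I(\T)$, the sets $V\in\mathcal U$ with $y\in\Conf_I(V)$ form a nonempty poset closed under intersection. Its nerve is contractible. The Seifert-van Kampen theorem \cite[Theorem A.3.1]{HA} says that an open cover with this property is a homotopy colimit diagram. Thus
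\[
\operatorname*{hocolim}_{V\in\mathcal U}\Half_V(I)\simeq\Half(I).
\]
The same holds for $\Half_{0,V}=\Half_0\cap\Half_V$. It therefore suffices to prove that
\begin{equation}\label{eq:local}
B(\Half_{0,V},\EE_1,A)\to B(\Half_V,\SC,(Z,A))
\end{equation}
is an equivalence for each $V\in\mathcal U$.

Let $V$ have $r$ components, and choose a configuration with one half-disk over each. Inserting $r$ operations into it gives a map to $\Half_V$ from the $r$-th tensor power of the right module $\SC(-,-)$ of operations with output $\mathsf h$. On centers, this map is induced by including $r$ half-disks into $r$ half-strips, so it is an aritywise equivalence. The bar construction on that tensor power is $A^{\sma r}$ up to equivalence, by the extra degeneracy. The same applies to $\EE_1$ and $\Half_{0,V}$. So both sides of \eqref{eq:local} are compatibly equivalent to $A^{\sma r}$.
\end{proof}

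\subsection{The cyclic bar construction}

\begin{proposition}
The spectrum $T$ is equivalent to $THH(A)$ as a genuine cyclotomic spectrum.
\end{proposition}

\begin{proof}
Choose equivalences of $\EE_1$-algebras $A\leftarrow A_1\to A_2$, with $A_1$ cofibrant and $A_2$ a cofibrant associative ring spectrum.

The action of $\EE_1$ on $\Lambda$ factors through the associative operad $\Ass$. For associative ring spectra $B$ there is a natural isomorphism
\begin{equation}\label{eq:lambda}
|N^\cyc B|\cong\Lambda\circ_\Ass B=\Lambda\circ_{\EE_1}B.
\end{equation}
It sends $(t_0,\dots,t_q;b_0\sma\dots\sma b_q)$ to the configuration with $b_i$ placed at $t_0+\dots+t_{i-1}$. Both sides preserve reflexive coequalizers, so it suffices to check this on a free algebra $\Ass\circ Y$. There both sides are
\[
\mathbb S\vee\bigvee_{l\ge1}(\T\times\Delta^{l-1})_+\sma_{C_l}Y^{\sma l},
\]
because the cyclic $(l-1)$-simplex has realization $\T\times\Delta^{l-1}$. Under \eqref{eq:lambda} the circle acts by rotation.

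The usual structure map of $|N^\cyc B|$ repeats the labels $m$ times and then applies the subdivision homeomorphism. That homeomorphism replaces $(t_i)$ by $m$ consecutive copies of $(t_i/m)$. The result is the pullback configuration, so this structure map is \eqref{eq:frob}.

Passing to diameters gives a map $\Half_0\to\Arc$. This map and the inclusion $\Lambda\to\Arc$ preserve pullbacks. They are aritywise equivalences: in positive arity, each component of each of the three spaces corresponds to a cyclic order, and is equivalent to $\T$ through the position of one piece. We obtain a zigzag
\[
T\leftarrow B(\Half_0,\EE_1,A_1)\to B(\Arc,\EE_1,A_2)\leftarrow B(\Lambda,\EE_1,A_2)\to|N^\cyc A_2|.
\]
By Lemma \ref{lem:frob} and Proposition \ref{prop:strict}, it consists of maps of strictly cyclotomic spectra. The first map is an equivalence by Lemma \ref{lem:collar}. The next two are equivalences by homotopy invariance. The last is the composite
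\[
B(\Lambda,\EE_1,A_2)\to B(\Lambda,\Ass,A_2)\cong|N^\cyc B(\Ass,\Ass,A_2)|\to|N^\cyc A_2|,
\]
and both arrows here are equivalences. An underlying equivalence of strictly cyclotomic spectra is a genuine one, so the proposition follows.
\end{proof}

\subsection{The $m$-fold cap product}

In this subsection all composites over $\EE_1$ are derived, and we work with homotopy $C_m$-actions. The description of $\cap^m$ by bimodule endomorphisms is compared with the simplicial one in \cite[Appendix F]{Rez}.

\begin{proposition}
Each $(0,\tilde x)\in\cO^\cap(m)^{C_m}$ acts by $\cap^m$.
\end{proposition}

\begin{proof}
The disks of $\tilde x$ have diameter less than $1/m$. So we can cut $\T$ into open sectors $S_1,\dots,S_m$ of length $1/m$, with the $j$-th disk lying over $S_j$.

For an $A$-bimodule $N$, consider configurations in $\Half_0$ having $m$ distinguished half-disks, the $j$-th of which lies over $S_j$. Label these by $N$ and the others by $A$, and let $\tau(N)$ be the resulting bar construction. This is the factorization homology of a circle with $m$ marked points. By excision \cite{AFT} it is the usual model for $\tr_m(N)$ with its $C_m$-action. Forgetting which half-disks are distinguished gives the standard equivalence from $\tau(A)$ to $T_0=\Half_0\circ_{\EE_1}A$. Since $\alpha$ is the evaluation map, $\cap^m$ is represented by
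\begin{equation}\label{eq:capmodel}
Z^{\sma m}\sma\tau(A^{sc})\xrightarrow{\ \alpha\text{ in each place}\ }\tau(A)\to T_0\to T.
\end{equation}
The source is identified with $Z^{\sma m}\sma T$ through $\tau(A^{sc})\to\tau(A)\to T_0\to T$.

Let $M'$ be the right $\EE_1$-module of configurations in $\Half$ with exactly $m$ disks, the $j$-th lying over $S_j$. Put $Y=M'\circ_{\EE_1}A$. Labelling the disks by $Z$ gives a $C_m$-map $\beta\colon Z^{\sma m}\sma Y\to T$. Forgetting the disks gives a $C_m$-map $f\colon Y\to T_0$. On centers, $f$ is the projection away from the contractible factor $\prod_jS_j\times(0,\infty)$. So $f$ is an equivalence.

There are two $C_m$-maps into $Y$. The first, $g_1\colon T_0\to Y$, stacks $\tilde x$ on top. The composite $fg_1$ only adds a constant to the height, so it is equivariantly homotopic to the identity. The composite $\beta(\id\sma g_1)$ is the action of $(0,\tilde x)$, restricted along $T_0\to T$.

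The second, $g_2\colon\tau(A^{sc})\to Y$, inserts the configurations defining $A^{sc}$ into the distinguished half-disks. The composite $fg_2$ is the identification $\tau(A^{sc})\to T_0$ used above. The composite $\beta(\id\sma g_2)$ is \eqref{eq:capmodel}, by the coequalizer relation defining $T$.

Both operations are therefore identified with $\beta(\id\sma f^{-1})$.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Connections and Kodaira-Spencer classes}\label{sec:connection}

In this section we show that the connection, the Kodaira-Spencer class and its $m$-fold cap product all come from one map of modules over $HH(R/k)$. We replace $A$ by a semifree resolution over $R$, and write $\Omega=\Omega^1_{R/k}$. In the $\Z/2$-graded case we adjoin an invertible variable of degree $2$ to both $k$ and $R$. The constructions below are unaffected by this base change.

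\subsection{The universal map}

Write $A^\natural_k$ and $A^\natural_R$ for the cyclic bar constructions over $k$ and over $R$. Let $H_\bullet=R^\natural_k$, with realization $H=HH(R/k)$, and let $J$ be the kernel of $H_\bullet\to R$. Then $A^\natural_k$ is a cyclic $H_\bullet$-module, and $A_k^\natural\otimes_{H_\bullet}R=A^\natural_R$. Hence
\[
HH(A/R)=HH(A/k)\otimes_HR.
\]

Let $F_\bullet$ be the cyclic abelian group with $F_q$ free on the $q+1$ tensor positions $e_0,\dots,e_q$. Its realization is the chain complex of $\T$. Let $K_\bullet$ be the kernel of the augmentation $F_\bullet\to\Z$. We choose the sign of the equivalence $|K_\bullet|\simeq\Z[1]$ so that the boundary map $\Z\to\Z[2]$ is $u$.

Write $r_i$ for $r\in R$ placed in position $i$. The rule $r_i-r_j\mapsto dr\otimes(e_i-e_j)$ identifies $J/J^2$ with $\Omega\otimes K_\bullet$. So we have an exact sequence of cyclic $H_\bullet$-modules, natural in $k\to R$,
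\begin{equation}\label{eq:universal}
0\to\Omega\otimes K_\bullet\to H_\bullet/J^2\to R\to0.
\end{equation}
Its boundary map is a map $\xi\colon R\to\Omega[2]$ of $\T$-equivariant $H$-modules. Contracting with a derivation $D$ gives $\xi_D\colon R\to R[2]$.

\subsection{The connection}

We recall Kaledin's construction of $\nabla$ \cite{Kal}, which is identified with Getzler's formula in \cite[\S3]{PVV}. Let $R^{(2)}$ be the quotient of $R\otimes_kR$ by the square of the ideal of the diagonal, and put $dr=1\otimes r-r\otimes1$. Form $A'=R^{(2)}\otimes_RA$ using the second copy of $R$, and regard it as an $R$-algebra using the first. It is a square-zero extension of $A$ by $\Omega\otimes_RA$.

Let $I$ be the ideal generated by $\Omega\otimes_RA$ in $(A')^\natural_R$, and put $E=(A')^\natural_R/I^2$. The projection $\pr\colon E\to A^\natural_R$ has kernel $\Omega\otimes_RA^\natural_R\otimes F_\bullet$. This kernel realizes to an induced $\T$-module, so $\pr$ is an equivalence on Tate constructions. Multiplying the copies of $R^{(2)}$ gives a map
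\[
E\to R^{(2)}\otimes_RA^\natural_R=(1\otimes A^\natural_R)\oplus(\Omega\otimes_RA^\natural_R).
\]
Let $c$ be its second component. The connection is $\nabla=-c\circ\pr^{-1}$.

\begin{lemma}\label{lem:connection}
The map $\id\otimes_H\xi_D\colon HH(A/R)\to HH(A/R)[2]$ induces $u\nabla_D$ on $HP_*(A/R)$.
\end{lemma}

\begin{proof}
The map $c$ restricts on the kernel of $\pr$ to the augmentation of $F_\bullet$. So there is an exact sequence
\[
0\to\Omega\otimes_RA_R^\natural\otimes K_\bullet\to E\xrightarrow{(\pr,c)}A^\natural_R\oplus(\Omega\otimes_RA^\natural_R)\to0.
\]
Over the second summand it restricts to the sequence $K_\bullet\to F_\bullet\to\Z$, tensored with $\Omega\otimes_RA^\natural_R$. The boundary map on that summand is therefore $u$.

The $k$-algebra map $a\mapsto1\otimes a$ induces a map $A^\natural_k\to E$ which is killed by $c$. It carries the action of $r_i-r_j$ to that of $dr\otimes(e_i-e_j)$. It thus identifies \eqref{eq:universal}, tensored with $A^\natural_k$, with the restriction of our sequence to the first summand. The boundary map on that summand is therefore $\id\otimes\xi$.

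Consecutive maps in an exact triangle compose to zero, so $(\id\otimes\xi)\circ\pr+u\,c=0$. On Tate constructions this reads $\id\otimes\xi=u\nabla$.
\end{proof}

From now on $u\nabla_D$ denotes the equivariant map $\id\otimes_H\xi_D$.

\subsection{The cap products}

Put $A^e=A\otimes_RA^\op$, and let
\[
Q_\bullet=R\otimes_{R\otimes_kR}B_k(A,A,A)_\bullet,\qquad Q_q=A^e\otimes_kA^{\otimes_kq}.
\]
This is a simplicial module over $A^e\otimes_RH_\bullet$, and $Q_\bullet\otimes_{H_\bullet}R$ is the $R$-linear bar resolution of $A$. Let $Q$ be its realization. We set
\[
\kappa_D=\id_Q\otimes_H\xi_D\colon A\to A[2].
\]
We have $Q_\bullet=B_R(A,R\otimes_kA,A)_\bullet$, and so $Q_\bullet/J^2Q_\bullet=B_R(A,A',A)_\bullet/I^2$. Thus $\kappa_D$ is the Hochschild class of the square-zero extension $A'\to A$, contracted with $D$. Up to the sign convention, this is the Kodaira-Spencer class of \cite[\S3]{PVV}.

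In the $R$-linear setting, $\tr_m$ is a functor from $A^e$-modules to $R$-modules with $C_m$-action. The operation $\cap^m(\kappa^{\otimes m},-)$ is $\tr_m(\kappa)$, where we use the canonical equivariant identification $R[2]^{\otimes_Rm}\simeq R[2m]$. See \cite[Appendices E--G]{Rez} for the comparison with the chain-level formulae.

The edgewise subdivision $\sd_mS^1$ of the simplicial circle has $m$ vertices. Collapsing them to a point gives a $C_m$-map $\sd_mS^1\to\bigvee_mS^1$. It induces a $C_m$-map of simplicial commutative rings
\[
\varpi\colon\sd_mH_\bullet\to H_\bullet^{\otimes_Rm}.
\]
After realization, this is a $C_m$-map $\varpi\colon H\to H^{\otimes_Rm}$ compatible with the augmentations to $R$.

\begin{lemma}\label{lem:pinch}
For $H$-modules $L$ there is a natural $C_m$-equivariant equivalence
\[
\tr_m(Q\otimes_HL)\simeq HH(A/k)\otimes_H\varpi^*(L^{\otimes_Rm}).
\]
For $L=R$ it is the usual identification of both sides with $HH(A/R)$. Consequently
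\[
\cap^m(\kappa_D^{\otimes m},-)=\id\otimes_H\Theta_D,\qquad\text{where }\ \Theta_D=\varpi^*(\xi_D^{\otimes m})\colon R\to R[2m].
\]
\end{lemma}

\begin{proof}
Represent $L$ by a simplicial dg $H_\bullet$-module $L_\bullet$ which is levelwise K-flat over $R$. Put $W_q=A^{\otimes_kq}\otimes_{R^{\otimes_kq}}L_q$. Then $Q_q\otimes_{H_q}L_q=A^e\otimes_RW_q$ is an induced bimodule. Its strict cyclic tensor power computes the derived one, and equals
\[
(A\otimes_RW_q)^{\otimes_Rm}=\big((A^\natural_k)_q\otimes_{H_q}L_q\big)^{\otimes_Rm}=(\sd_mA^\natural_k)_q\otimes_{(\sd_mH)_q}L_q^{\otimes_Rm}.
\]
This identification is natural in $L_\bullet$, and $C_m$ rotates the $m$ blocks on both sides.

We check that it is simplicial. The degeneracies and the faces $d_i$ with $i<q$ act within each block, in the same way on both sides. On both sides, $d_q$ multiplies the last copy of $A$ in each block into the first copy of $A$ in the next block, and applies $d_q$ to each $L_q$. This is consistent with the module structures because $\varpi$ identifies the initial copies of $R$ in all the blocks.

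Now take realizations. Since $\Delta^\op$ is sifted, realization commutes with $\tr_m$ and with derived tensor products. Edgewise subdivision identifies $|\sd_mA^\natural_k|$, as a module over $|\sd_mH_\bullet|$, with $HH(A/k)$ as a module over $H$, compatibly with $C_m$. This gives the equivalence. For $L_\bullet=R$, both simplicial objects are $\sd_mA^\natural_R$.

For the last assertion, apply naturality to $\xi_D$. By \eqref{eq:universal}, this map is represented by a zigzag of simplicial $H_\bullet$-modules.
\end{proof}

The case $m=1$ says that the map underlying $u\nabla_D$ is the cap product with $\kappa_D$. So our sign is the one fixed in the introduction.

\section{Computing the $p$-curvature}\label{sec:pcurv}

By Lemmas \ref{lem:connection} and \ref{lem:pinch}, we must compare $\xi_D^m$ with $\Theta_D$. Neither map involves $A$, and one example will suffice.

\subsection{The affine line}

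\begin{proposition}\label{prop:line}
Let $k=\Z$, $R=\Z[x]$ and $D=\partial_x$. Then $\Theta_D=\xi_D^m$ as maps of $C_m$-equivariant $H$-modules.
\end{proposition}

\begin{proof}
Give $x$ weight $1$. All the constructions of Section \ref{sec:connection} respect weights, and $\xi_D$ has weight $-1$. Let $\mathcal E^w$ be the spectrum of graded $H$-module maps $R\to R$ of weight $w$, with its $C_m$-action. Both $\Theta_D$ and $\xi_D^m$ are elements of $\pi_{-2m}(\mathcal E^{-m})^{hC_m}$.

We first show that such elements are determined nonequivariantly. By the Hochschild-Kostant-Rosenberg theorem, $H$ has homotopy groups $R$ in degree $0$ and $R\,dx$ in degree $1$, and no others. The map $H\to|H_\bullet/J^2|$ is an isomorphism on these groups. So \eqref{eq:universal} gives a cofiber sequence $H\to R\to R\,dx[2]$. Mapping it into $R$ gives fiber sequences
\[
\mathcal E^{w+1}[-2]\to\mathcal E^w\to R_w,
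\]
where $R_w$ is the weight $w$ part of $R$. Since $R_w=0$ for $w<0$, we obtain $\mathcal E^{-m}\simeq\mathcal E^0[-2m]$.

Now $H$ is connective and $R$ is discrete, so $\mathcal E^0$ has no homotopy in positive degrees. Hence $\pi_j\mathcal E^{-m}=0$ for $j>-2m$. It follows that the forgetful map
\[
\pi_{-2m}(\mathcal E^{-m})^{hC_m}=(\pi_{-2m}\mathcal E^{-m})^{C_m}\to\pi_{-2m}\mathcal E^{-m}
\]
is injective.

We may therefore forget the action. Let $\epsilon_j\colon H^{\otimes_Rm}\to H$ be the identity on the $j$-th factor and the augmentation on the others. Then $\xi_D^{\otimes m}$ is the composite of the $m$ maps $\epsilon_j^*\xi_D$. The map $\epsilon_j\varpi$ is obtained by tensoring $R$ with the self-map of the circle which collapses all but the $j$-th of $m$ arcs. That self-map has degree one. So $\epsilon_j\varpi$ is homotopic to the identity, as a map of graded commutative algebras augmented to $R$. Thus $\varpi^*\epsilon_j^*\xi_D=\xi_D$ for each $j$, and $\Theta_D=\xi_D^m$ nonequivariantly.
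\end{proof}

\subsection{Proof of Theorem \ref{thm:pcurv}}

\begin{proof}[Proof of part (1)]
Suppose first that $R=k[x]$. Then $H$, $\xi_D$ and $\Theta_D$ are obtained by base change from $\Z[x]$, so Proposition \ref{prop:line} holds for $R$. Tensoring it over $H$ with $HH(A/k)$ gives the claim, by Lemmas \ref{lem:connection} and \ref{lem:pinch}.

Next let $R=k[x_1,\dots,x_n]$, and put $k'=k[x_j:j\neq i]$. The sequence \eqref{eq:universal} is natural in the ground ring. So $u\nabla_{\partial_i}$ and $\kappa_{\partial_i}$ are the same whether they are formed over $k$ or over $k'$. Since $R=k'[x_i]$, the first case applies.

In general, put $R_0=k[x_1,\dots,x_n]$. The cotangent complex of $R_0\to R$ vanishes, so the Hochschild-Kostant-Rosenberg filtration gives $HH(R/R_0)\simeq R$. Hence the collapse map
\[
HH(A/R_0)\to HH(A/R_0)\otimes_{HH(R/R_0)}R=HH(A/R)
\]
is a $\T$-equivariant equivalence. By naturality of \eqref{eq:universal}, it intertwines the two maps $u\nabla_{\partial_i}$.

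By naturality of \eqref{eq:universal} and of $Q_\bullet$, the class $\kappa_{\partial_i}$ over $R$ restricts, as a map of $R_0$-linear bimodules, to the class $\kappa_{\partial_i}$ over $R_0$. For an $R$-linear bimodule $N$, the collapse map from $\tr_m(N)$ formed over $R_0$ to $\tr_m(N)$ formed over $R$ is natural in $N$. So the equivalence also intertwines the two $m$-fold cap products. The claim for $R$ follows from the claim for $R_0$.
\end{proof}

\begin{proof}[Proof of part (2)]
For an $\F_p$-module $Y$ with $\T$-action, there is a natural decomposition
\[
\pi_*Y^{tC_p}=\pi_*Y^{t\T}\oplus\theta\,\pi_*Y^{t\T}
\]
by \cite[Lemma IV.4.12]{NS}. So $u\nabla_D$ acts on $\pi_*HH(A/R)^{tC_p}$ by the $\theta$-linear extension of its action on $HP_*(A/R)$.

The operators $\nabla_{\partial_i}$ commute. To see this, pass to $R_0$ as above. There $H$ is the tensor product of the algebras $HH(k[x_i]/k)$, and the maps $\xi_{\partial_i}$ act on different factors. Thus $\nabla$ is integrable. Its $p$-curvature $\psi(D)=\nabla_D^p-\nabla_{D^p}$ is then additive in $D$, and $\psi(fD)=f^p\psi(D)$ for $f\in R$ \cite[Proposition 5.2]{Ka}.

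The right hand side has the same two properties. The class $\kappa_D$ is $R$-linear in $D$, and $\tr_p(f\kappa)=f^p\tr_p(\kappa)$ because the tensor products are taken over $R$. The mixed terms in $\tr_p(\kappa+\kappa')$ are permuted freely by $C_p$. Their sum therefore factors through an induced $C_p$-module, and vanishes on Tate constructions.

Every derivation is an $R$-linear combination of the $\partial_i$, so it suffices to take $D=\partial_i$. The derivation $\partial_i^p$ kills all the coordinates, and hence is zero. By part (1) with $m=p$,
\[
\psi(\partial_i)=u^{-p}(u\nabla_{\partial_i})^p=u^{-p}\,\cap^p(\kappa_{\partial_i}^{\otimes p},-).\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABG} V.~Angeltveit, A.~Blumberg, T.~Gerhardt, M.~Hill, T.~Lawson and M.~Mandell, \emph{Topological cyclic homology via the norm}, Doc. Math. 23 (2018).

\bibitem{Ant} B.~Antieau, \emph{Filtrations and cohomology II: the Gauss-Manin connection}, arXiv:2511.14731.

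\bibitem{AFT} D.~Ayala, J.~Francis and H.~L.~Tanaka, \emph{Factorization homology of stratified spaces}, Selecta Math. 23 (2017).

\bibitem{AMR} D.~Ayala, A.~Mazel-Gee and N.~Rozenblyum, \emph{Factorization homology of enriched $\infty$-categories}, arXiv:1710.06414.

\bibitem{BM} A.~Blumberg and M.~Mandell, \emph{The homotopy theory of cyclotomic spectra}, Geom. Topol. 19 (2015).

\bibitem{BDS} M.~Brun, B.~I.~Dundas and M.~Stolz, \emph{Equivariant structure on smash powers}, arXiv:1604.05939.

\bibitem{Ch1} Z.~Chen, \emph{The Getzler-Gauss-Manin connection and Kontsevich-Soibelman operations on the periodic cyclic homology}, arXiv:2601.16437.

\bibitem{Ch2} Z.~Chen, \emph{$p$-curvature in non-commutative Hodge theory and the Kontsevich-Soibelman operad}, arXiv:2609.26765.

\bibitem{Get} E.~Getzler, \emph{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}, Israel Math. Conf. Proc. 7 (1993).

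\bibitem{HHR} M.~Hill, M.~Hopkins and D.~Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).

\bibitem{Hor} G.~Horel, \emph{Factorization homology and calculus \`a la Kontsevich Soibelman}, arXiv:1307.0322.

\bibitem{Hv} A.~Horev, \emph{Genuine equivariant factorization homology}, arXiv:1910.07226.

\bibitem{Iw} I.~Iwanari, \emph{Differential calculus of Hochschild pairs for infinity-categories}, SIGMA 16 (2020), 097.

\bibitem{Kal} D.~Kaledin, \emph{Cyclic homology with coefficients}, in Algebra, Arithmetic, and Geometry, Vol.~II, Progr. Math. 270.

\bibitem{Ka} N.~Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).

\bibitem{Lon} G.~Lonergan, \emph{Steenrod operators, the Coulomb branch and the Frobenius twist}, Compos. Math. 157 (2021).

\bibitem{HA} J.~Lurie, \emph{Higher Algebra}, 2017.

\bibitem{MM} M.~Mandell and J.~P.~May, \emph{Equivariant orthogonal spectra and $S$-modules}, Mem. Amer. Math. Soc. 159 (2002).

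\bibitem{NS} T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{PS} D.~Pavlov and J.~Scholbach, \emph{Admissibility and rectification of colored symmetric operads}, J. Topol. 11 (2018).

\bibitem{PVV} A.~Petrov, D.~Vaintrob and V.~Vologodsky, \emph{The Gauss-Manin connection on the periodic cyclic homology}, Selecta Math. 24 (2018).

\bibitem{Rez} S.~Rezchikov, \emph{Noncommutative Cartier Formulae}, arXiv:2607.05360.

\bibitem{Sei} P.~Seidel, \emph{$P$-curvature from a TQFT viewpoint}, arXiv:2611.07943.

\bibitem{Th} J.~Thomas, \emph{Kontsevich's Swiss cheese conjecture}, Geom. Topol. 20 (2016); arXiv:1011.1635.

\end{thebibliography}

\end{document}
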